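\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bLS}{\mathbf{LS}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fF}{\mathfrak{F}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\tw}{\mathrm{tw}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\mass}{\mathrm{mass}}
\newcommand{\eps}{\varepsilon}
\newcommand{\step}[1]{\medskip\noindent\underline{#1}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
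\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[Sharp estimates under a generic condition]{Oscillatory integral operators and variable Schr\"odinger propagators in $\R^3$: sharp estimates under a generic condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study positive-definite H\"ormander-type oscillatory integral operators in $\R^3$ whose phase has contact order $4$, an open and dense condition. We prove the $L^p$ estimate, with an $\eps$-loss, for $p\geq 16/5$. This range is sharp: the estimate fails for $p<16/5$ whenever such a phase is quadratic. The same exponent governs local smoothing for the corresponding variable Schr\"odinger propagators. The proof combines polynomial partitioning and refined decoupling with a new incidence bound, which measures how planar families of curved tubes are forced to twist.
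\end{abstract}

\maketitle
\tableofcontents

\section{Background}

\subsection{Oscillatory integral operators and variable Schr\"odinger propagators}
Write $\bx=(x,t)\in\R^2\times\R$, and let $\D_\rho$ be the set of $(\bx;y)\in\R^3\times\R^2$ with $|x|,|t|,|y|<\rho$. Let $\phi\in C^\infty(\D_1)$ be real-valued and assume:
\begin{itemize}
\item[H1)] $\det\partial^2_{xy}\phi\neq0$.
\end{itemize}
Near the origin, the equation $\partial_y\phi(\bx;y)=\omega$ then defines a curve $t\mapsto(\gamma_{y,\omega}(t),t)$. We call $y$ its \emph{label}, and attach to it the symmetric matrix
\[
M(t):=\partial^2_{yy}\phi(\gamma_{y,\omega}(t),t;y).
\]
H\"ormander's curvature condition says that $M'(t)$ is invertible. We assume its elliptic form:
\begin{itemize}
\item[H2$^+$)] $M'(t)$ is definite along every curve.
\end{itemize}
Such a $\phi$ is a \emph{positive-definite H\"ormander-type phase}. It is \emph{quadratic} if
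\[
\phi(\bx;y)=\langle x,y\rangle+\tfrac12\langle M(t)y,y\rangle .
\]
Quadratic phases describe Schr\"odinger equations with time-dependent coefficients.

For $\lambda\geq1$ and an amplitude $a$, set
\[
S^\lambda f(\bx):=\int e^{i\lambda\phi(\bx/\lambda;y)}a(\bx/\lambda;y)f(y)\,\ud y,
\qquad U^\lambda f:=S^\lambda\hat f .
\]
Following \cite{CGGHIW}, we call $S^\lambda$ a \textbf{H\"ormander-type operator} and $U^\lambda$ a \textbf{variable Schr\"odinger propagator}.

\begin{definition}
Let $2\leq p\leq\infty$.
\begin{enumerate}[I)]
\item $\bH_p(\phi)$ is the statement that, for some $\rho>0$, all $a\in C_c^\infty(\D_\rho)$ and all $\eps>0$,
\[
\|S^\lambda f\|_{L^p(\R^3)}\lesssim_{\phi,a,\eps}\lambda^{\eps}\|f\|_{L^p(\R^2)} .
\]
\item $\bLS_p(\phi)$ is the same statement for the inequality
\[
\|U^\lambda f\|_{L^p(\R^3)}\lesssim_{\phi,a,\eps}\lambda^{1-2/p+\eps}\|f\|_{L^p(\R^2)} .
\]
\end{enumerate}
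\end{definition}
The power $1-2/p$ is the one in the local smoothing conjecture for the free Schr\"odinger equation.

\subsection{Universal estimates and generic failure}
H\"ormander \cite{Hormander} asked whether $\bH_p(\phi)$ always holds for $p\geq3$. Stein \cite{Stein} proved it for $p\geq4$. For positive-definite phases it holds for $p\geq10/3$, and no larger range is valid for all of them \cite{Lee,BG,GHI}. For the paraboloid, $\bH_p$ is the restriction problem, where the full range has recently been announced \cite{OpenAI}. We do not use that result.

The paraboloid is not typical. Bourgain \cite{Bourgain} showed that for a generic phase $\bH_p(\phi)$ fails for some $p>3$; see also \cite{GWZ}. He also began the search for conditions under which the universal range can be improved. Chen, Gan, Guo, Hickman, Iliopoulou and Wright \cite{CGGHIW} obtained some improvement, for both $S^\lambda$ and $U^\lambda$, under weak non-compression hypotheses. Their result for $S^\lambda$ was extended to all signatures in \cite{BHR}. This leaves open what the correct range is once a generic condition is imposed.

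\subsection{Contact order}
The natural generic condition is due to Dai, Gong, Guo and Zhang \cite{DGGZ}.

\begin{definition}
The phase $\phi$ has \emph{contact order $4$} if, for the curve with label $0$ through the origin, the Wronskian of the five functions
\begin{equation}\label{eq:five}
1,\quad M_{11},\quad M_{12},\quad M_{22},\quad \det M
\end{equation}
does not vanish at $t=0$.
\end{definition}

This is the least possible contact order. The condition is open and dense, both among all phases and among quadratic ones. An example is the quadratic phase with $M_{11}=t+t^2$, $M_{12}=t^3$ and $M_{22}=t-t^2$. Under this condition, $\bH_p(\phi)$ was proved for $p\geq33/10$ in \cite{DGGZ}; see also \cite{GLX}.

\section{Main results and overview of the argument}

\subsection{The sharp range}

\begin{theorem}\label{thm:main}
Let $\phi$ be a smooth positive-definite H\"ormander-type phase of contact order $4$.
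\begin{enumerate}[I)]
\item $\bH_p(\phi)$ holds for all $p\geq16/5$.
\item If $\det\partial^2_{yy}\phi(0;0)\neq0$, then $\bLS_p(\phi)$ holds for all $p\geq16/5$.
\end{enumerate}
\end{theorem}

The extra hypothesis in II) says that the times under consideration lie away from the focal times of the flow. The exponent $16/5$ cannot be lowered.

\begin{theorem}\label{thm:sharp}
Let $\phi$ be any quadratic positive-definite H\"ormander-type phase of contact order $4$, and let $2\leq p<16/5$.
\begin{enumerate}[I)]
\item $\bH_p(\phi)$ fails, even with $\|f\|_{L^\infty}$ on the right-hand side.
\item If $\det M(0)\neq0$, then $\bLS_p(\phi)$ fails.
\end{enumerate}
\end{theorem}

\subsection{Context for the results}\mbox{}\medskip

\noindent i) \emph{Scope.} The two theorems give the exact range for the class of phases of contact order $4$. They also give the exact range for each member of an open dense set of positive-definite quadratic phases. Theorem~\ref{thm:main} requires neither analyticity nor translation invariance. We do not decide whether an individual non-quadratic phase can do better than $16/5$, and we do not remove the $\eps$-loss.\medskip

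\noindent ii) \emph{Earlier methods.} We use Guth's polynomial partitioning \cite{Guth,GHI}, in a weighted $L^2$ form close to \cite{DGL}, with semialgebraic arguments as in \cite{KR}. The distinction between flat and ruled parts of a surface appears in \cite{Zahl}. The idea of counting the tubes which join distant pieces of the walls goes back to Wang's brooms \cite{Wang}. Pairing refined decoupling with a two-ends incidence bound is the method of Wang and Wu \cite{WW}. Their incidence bound rests on Wolff's hairbrush \cite{Wolff}, which is unavailable for generic curves \cite{Wisewell}. Our substitute is Lemma~\ref{lem:count}. It exploits the non-existence of planes, as do the arguments of Sogge \cite{Sogge} and Nadjimzadah \cite{Nadjimzadah}.

\subsection{Overview of the proof}
After rescaling we work on a cube of side $R$, in which the curves are straight up to a relative error $r$. We must bound $h^{16/5}|X|$, where $X$ is the set on which the output exceeds $h$. Let $\fF$ be the $L^2$ mass of the data. We may suppose that the data live on a band of width $w$, where $w=1$ or $w=r$.\medskip

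\noindent i) \emph{Finding planar structure.} Polynomial partitioning produces an angle $\eta$ and a number $D$ such that, near each point of $X$, the relevant directions lie within $\eta$ of a plane, and
\[
h^4|X|\lessapprox \eta wD^{-1}\fF .
\]

\noindent ii) \emph{Twisting.} Follow the planar bush at one point to a distant point. Contact order $4$ forces it to meet the plane at the second point at an angle of at least about $r^3$. This limits the number of tubes in a bush.\medskip

\noindent iii) \emph{Refined decoupling.} The bound from ii) leads to
\[
h^6|X|^2\lessapprox (D/\eta w)^{1/2}\fF^2 .
\]
Squaring this and multiplying by the bound in i) gives $h^{16}|X|^5\lessapprox\fF^5$.

\section{Examples and applications}

\subsection{Sharpness}
The example is a version of Bourgain's compression construction \cite{Bourgain}.

\begin{proof}[Proof (of Theorem~\ref{thm:sharp} I))]
There are times arbitrarily close to $0$ at which $M'$, $M''$, $M'''$ are linearly independent. Otherwise $1,M_{11},M_{12},M_{22}$ would be linearly dependent on intervals arbitrarily close to $0$, contradicting the contact order hypothesis. Translate such a time to $0$. By modulating $f$ we may assume that $M(0)=0$.

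Choose a symmetric matrix $B$ with $\tr(BM(t))=\det M(t)+O(t^4)$. Then $B\neq0$ and $\tr(BM'(0))=0$, so $\det B\leq0$ by H2$^+$). Hence we can add a real skew matrix to $B$ to make it singular. Let $A$ be the adjugate of the result. Then $A\neq0$ and
\[
\det(A-M(t))=\det M(t)-\tr(BM(t))=O(t^4).
\]
So the singular values of $A-M(t)$ are $O(1)$ and $O(t^4)$.

Put $r:=\lambda^{-1/7}$ and $R:=\lambda r=r^{-6}$. Take about $R$ points $y_j$, separated by $R^{-1/2}$, in a small disc. For a bump function $\psi\geq0$ let
\[
f_j(y):=e^{-i\lambda\langle Ay_j,y\rangle}\psi(R^{1/2}(y-y_j)).
\]
For a suitable amplitude, $|S^\lambda f_j|\gtrsim R^{-1}$ on the tube
\[
T_j:=\{|t|\leq cR,\ |x-\lambda(A-M(t/\lambda))y_j|\leq cR^{1/2}\}.
\]
The volumes of these tubes add up to about $R^3$. Since $\lambda r^4=R^{1/2}$, their union has volume $O(\lambda R^{3/2})=O(r^2R^3)$. By the inequalities of Khintchine and H\"older, some $f=\sum\pm f_j$ satisfies $\|f\|_\infty\lesssim1$ and
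\[
\|S^\lambda f\|_p^p\gtrsim R^{-p}\int\Big(\sum_j\chi_{T_j}\Big)^{p/2}\gtrsim R^{3-p}r^{2-p}=\lambda^{(16-5p)/7}.\qedhere
\]
\end{proof}

\subsection{Application to propagators}

\begin{proof}[Proof (of part II) of both theorems, given part I))]
Let $\phi^*(\bx;z)$ be the critical value of $y\mapsto\phi(\bx;y)-\langle z,y\rangle$. By stationary phase, up to a rapidly decaying error,
\[
U^\lambda f(\bx)=\lambda\int e^{i\lambda\phi^*(\bx/\lambda;z)}a_\lambda(\bx/\lambda;z)f(\lambda z)\,\ud z ,
\]
where the amplitudes $a_\lambda$ are bounded in $C_c^\infty$. The phase $\phi^*$ satisfies H1) and has the same curves as $\phi$, with $M$ replaced by $-M^{-1}$. This preserves H2$^+$). It also preserves the contact order, since it divides the span of \eqref{eq:five} by $\det M$. The proof of Theorem~\ref{thm:main} I) is uniform over bounded sets of amplitudes, so $\bLS_p(\phi)$ follows.

If $\phi$ is quadratic, then so is $\phi^*$, after the substitution $x\mapsto M(t)^{-1}x$ and the removal of a function of $\bx$. The example above then disproves $\bLS_p(\phi)$ for $p<16/5$.
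\end{proof}

It remains to prove Theorem~\ref{thm:main} I). By interpolation with $L^\infty$ we may fix $p:=16/5$.

\section{Preliminaries}

\subsection{Model operators}
Fix $\eps_0>0$ and cover the support of $a$ by balls of radius $\lambda^{-\eps_0}$, at a cost of $\lambda^{C\eps_0}$. On each ball replace $\phi$ by its Taylor polynomial of degree $N=N(\eps_0)\geq6$, chosen so that $\lambda$ times the remainder is bounded in $C^{20}$. The remainder joins the amplitude, which we then remove by expanding it in a Fourier series. So we may assume that $\phi$ is a polynomial of degree at most $N$. The hypotheses hold uniformly on a neighbourhood of the ball whose size does not depend on $\lambda$.

Let $0<\theta,r\leq\lambda^{-\eps_0}$ satisfy $R:=\lambda\theta^2r\geq1$, and fix a centre $(\bx_0;y_0)$. Put $\phi_0(\bx;y):=\phi(\bx;y)-\phi(\bx_0;y)$, and define $\bx'=(x',t')$ by
\[
\partial_y\phi_0(\bx;y_0)=\theta rx',\qquad t=t_0+rt' .
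\]
The \emph{model phase} is
\[
\varphi(\bx';y'):=(\theta^2r)^{-1}\big(\phi_0(\bx;y_0+\theta y')-\phi_0(\bx;y_0)\big).
\]
We drop the primes. The following properties hold uniformly on any fixed bounded set, with error terms measured in any fixed $C^k$ norm. Note that $\theta,r\leq R^{-\eps_0}$.

\begin{itemize}
\item[(M1)] By Taylor's theorem, $\varphi=\varphi_0+O(r)$, where $\varphi_0$ is linear in $\bx$. Also $\varphi_0=\langle x,y\rangle+\frac12t\langle Ay,y\rangle+O(\theta)$ with $A$ definite. So the curve with label $y$ has slope $v(y)+O(r)$ everywhere, for a diffeomorphism $v$. The curve through $(x,s)$ with slope $u$ there is $t\mapsto x+(t-s)u+O(r)$.
\item[(M2)] The phase $\varphi$ is semialgebraic of complexity $O_N(1)$. By B\'ezout's theorem, a curve meets the zero set of a polynomial of degree $d$ in $O_N(d)$ points, unless it lies in that set.
\item[(M3)] Along a curve, $\partial^2_{yy}\varphi=r^{-1}M(t_0+rt)+\text{constant}$, where $M$ belongs to the corresponding curve of $\phi$.
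\end{itemize}
We freely use the standard bounds for semialgebraic sets and functions \cite{BPR}.

The \emph{model operator at scale $R$} is
\[
Ef(\bx):=\int e^{i\Phi(\bx;y)}f(y)\,\ud y,\qquad \Phi(\bx;y):=R\varphi(\bx/R;y).
\]
Set $\delta:=R^{-1/2}$, and let $\|f\|_*^2$ be the largest average of $|f|^2$ over a disc of radius $\delta$.

\begin{proposition}\label{prop:model}
For all $\eps>0$, every model operator and every $f$ supported in the unit disc,
\begin{equation}\label{eq:model}
\int_{[-R,R]^3}|Ef|^p\leq C_\eps R^\eps\|f\|_2^2\|f\|_*^{p-2}.
\end{equation}
\end{proposition}

Taking $\theta=r=\lambda^{-\eps_0}$ gives $\|S^\lambda f\|_p^p\lesssim\lambda^{C\eps_0}\|f\|_2^2\|f\|_\infty^{p-2}$. A dyadic decomposition of $|f|$ then proves Theorem~\ref{thm:main} I).

\subsection{The induction}
We prove Proposition~\ref{prop:model} by induction on $R$, for $\eps$ small compared with $\eps_0$. The case of bounded $R$ is trivial. Assume the result at all scales up to $R/2$, and put $\fB:=C_\eps R^\eps$. The induction has $O(\log\lambda)$ generations, each of which moves the centre by $O(\lambda^{-\eps_0})$. So it never leaves the region where the hypotheses hold.

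Let $\beta\in\{\eps^3,\eps^5\}$ and set
\[
H:=R^\beta,\qquad\kappa:=H^{-C_1/\eps},
\]
where $C_1$ is a large absolute constant. We ignore the rounding of scales to powers of $4$. Exponents denoted by $C$ are absolute. Implied constants may depend on $\phi$, $N$ and $\eps$, but not on $C_\eps$. We write $A\lessapprox B$ or $A=O^*(B)$ for $|A|\lesssim\kappa^{-C}B$. Thus $r\kappa^{-C}\ll1$. An error is \emph{negligible} if it is a very large negative power of $R$ times the $L^2$ norm of the data, and we omit such errors.

\begin{lemma}\label{lem:IH}
Suppose that $g$ has bounded support and $\|g\|_*\lesssim1$. Then the following hold on any cube of side $O(R)$ about the origin.
\begin{enumerate}[i)]
\item If $g$ is supported in a disc of radius $H^{-1}$, then $\int|Eg|^p\lesssim H^{-2/5}\fB\|g\|_2^2$.
\item If $I$ is an interval of length $O(\kappa R)$, then $\int_{t\in I}|Eg|^p\lesssim\kappa^\eps\fB\|g\|_2^2$.
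\end{enumerate}
\end{lemma}

\begin{proof}
This is the usual rescaling. The models with parameters $(\theta/H,r)$ and $(\theta,\kappa r)$ have scales $R/H^2$ and $\kappa R$. Group the wave packets of $g$ according to the parallel boxes on which these models live, apply \eqref{eq:model} on each box, and sum using $L^2$ orthogonality. In i) the change of variables contributes $H^{-(2p-6)}=H^{-2/5}$. In ii) the norm $\|\cdot\|_*$ is taken over larger discs, so it does not increase.
\end{proof}

A \emph{band} is a set $\{y:|\langle\nu,v(y)\rangle-c|\leq r\}$ with $|\nu|=1$. Let $\cC$ be the best constant that can replace $C_\eps R^\eps$ in \eqref{eq:model} for the given model. Let $\cC^\flat$ be the corresponding constant when $f$ is supported in a band, with the disc and the cube doubled. If $r<\delta$, we set $\cC^\flat:=0$.

\begin{proposition}\label{prop:step}
For either value of $\beta$,
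\[
\cC^\flat\lesssim\kappa^{-C}+H^{-1/4}\fB,\qquad
\cC\lesssim\kappa^{-C}(1+\cC^\flat)+H^{-1/4}\fB .
\]
\end{proposition}

Using the first bound with $\beta=\eps^3$ and the second with $\beta=\eps^5$ gives $\cC\lesssim R^{\eps/2}+R^{-\eps^5/4}\fB$. This closes the induction for large $R$.

We prove the two bounds together. In the \emph{general case} we put $w:=1$, and in the \emph{band case} we put $w:=r\geq\delta$.

\subsection{Wave packets}
Let $B$ be a cube of side $\rho\leq R$ with centre $\bx_B$. We use the standard decomposition $g=\sum_Tg_T$ at scale $\rho$ \cite{GHI}. Here $g_T$ is a multiple of $e^{-i\Phi(\bx_B;y)-i\langle\omega_T,y\rangle}$ times a bump function on the disc of radius $\rho^{-1/2}$ about $y_T$. The pairs $(y_T,\omega_T)$ range over a lattice of spacing $(\rho^{-1/2},\rho^{1/2})$. For any set $\T$ of packets,
\[
\Big\|\sum_{T\in\T}g_T\Big\|_2^2\lesssim\sum_{T\in\T}\|g_T\|_2^2\lesssim\|g\|_2^2 .
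\]
The \emph{core} of the tube $T$ is the curve $\partial_y\Phi(\bx;y_T)-\partial_y\Phi(\bx_B;y_T)=\omega_T$. Suppose that $b$ is smooth at scale $\rho^{-1/2}$. Then $E(bg_T)$ is negligible at points of $B$ further than $H\rho^{1/2}$ from the core.

We need the variable coefficient form of the refined decoupling theorem of \cite{GIOW}.

\begin{theorem}[{\cite[Theorem 5.1]{ILX}}; see also \cite{BHR}]\label{thm:dec}
Let $(g_T)_{T\in\T}$ be wave packets at scale $R$ with $\|g_T\|_2\lesssim\alpha$. Suppose that each point of a set $Y$ lies within $HR^{1/2}$ of at most $\nu$ of the cores. Then
\[
\int_Y\Big|\sum_{T\in\T}Eg_T\Big|^4\lesssim H^C\nu\alpha^4\#\T .
\]
\end{theorem}
The bump function may vary with $T$, as one sees by expanding it in a Fourier series.

\subsection{Atoms}
Fix a smooth partition of unity $(\psi_s)$ in $y$ at scale $H^{-1}$. We call the indices $s$ \emph{sectors}. Two sectors are \emph{separated} if the supports are at least $10/H$ apart.

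Let $\delta\leq\eta\leq H^{-5}$. Take a partition of unity $(\psi_\tau)$ subordinate to discs $\tau$ of radius $\eta$, with centres $y_\tau$. Let $\tilde\psi_\tau$ equal $1$ on $\tau$ and be supported in $2\tau$. A \emph{bump on $\tau$} is a function $b$ supported in $\tau$ with $|\partial^jb|\leq\eta^{-|j|}$ for $|j|\leq K$, where $K$ is large compared with $1/\beta$.

An \emph{atom} is a pair $(Q,\tau)$, where $Q$ is a dyadic cube of side $(H\eta)^{-1}$ with centre $\bx_Q$. Its size is
\[
\fm_g(Q,\tau):=\sup_b|E(bg)(\bx_Q)|,
\]
where $b$ ranges over the bumps on $\tau$. For each $\tau$, tile the plane by squares of side $\eta^{-1}$. Their preimages under $\partial_y\Phi(\,\cdot\,;y_\tau)$ are the \emph{strands} of $\tau$. An atom $(Q,\tau)$ belongs to the strand of $\tau$ which contains $\bx_Q$.

\begin{lemma}\label{lem:atoms}
\begin{enumerate}[a)]
\item For atoms which lie in distinct strands and in a common ball of radius $O(\eta^{-2})$, we have $\sum\fm_g(Q,\tau)^2\lesssim\eta^2\|g\|_2^2$.
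\item Let $\bx\in Q$, or let $\bx$ be a point of the strand of $(Q,\tau)$ within $O(\eta^{-2})$ of $Q$. Then
\[
\fm_g(Q,\tau)\lesssim\sum_{k\in\Z^2}(1+|k|)^{-K}\big|E(\tilde\psi_\tau e^{i\langle k,\cdot\rangle/\eta}g)(\bx)\big| .
\]
\item If $Y$ is a union of cubes $Q$, then
\[
\sum_{Q\subset Y}|Q|\Big(\sum_\tau\fm_g(Q,\tau)^2\Big)^{p/2}\lesssim\sup_{|g'|\leq|g|}\int_Y|Eg'|^p .
\]
\item Let $F=\sum_\tau E(b_\tau g)$, where the $b_\tau$ are bumps on some of the discs meeting a sector $s$. Let $S^2=\sum\fm_g(Q,\tau)^2$, summed over those discs. Then $\int_Q|F|^2\lesssim H^C|Q|S^2$. Let $F'$, $S'$ be defined likewise for a sector separated from $s$. If the directions at $\bx_Q$ of all the labels involved lie within $H^C\eta$ of one plane, then
\[
\int_Q|FF'|^2\lesssim H^C|Q|S^2S'^2 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $|\bx-\bx'|\lesssim\eta^{-2}$. Then on $\tau$ the function $\Phi(\bx;y)-\Phi(\bx';y)$ is its linearisation at $y_\tau$ plus a term which is smooth and bounded at scale $\eta$. Integration by parts and Schur's test give a). Expanding a bump in a Fourier series gives b). Part c) follows from b) and the inequalities of Minkowski and Khintchine.

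For d), put $\xi_\tau:=\partial_\bx\Phi(\bx_Q;y_\tau)$. Within $\eta^{-1}$ of $Q$, the function $E(b_\tau g)$ is $e^{i\langle\bx,\xi_\tau\rangle}$ times a function of size $O(\fm_g(Q,\tau))$ which is smooth at scale $\eta^{-1}$. So the first bound follows from almost orthogonality.

For the second bound, (M1) shows that the $\xi_\tau$ lie within $H^C\eta$ of a curve which is $O(R^{-\eps_0})$-close in $C^2$ to a parabola. Its tangent lines in the two sectors make an angle $\gtrsim H^{-1}$. Hence each $\eta$-ball contains $O(H^C)$ of the sums $\xi_\tau+\xi_{\tau'}$, and almost orthogonality applies again. This is the planar argument of \cite{BG}.
\end{proof}

\section{Non-concentration}\label{sec:geom}

In this section we assume that $\delta\leq\eta<w\delta^{1/2}$, and we put $L:=R^{1/2}/w$. Then
\begin{equation}\label{eq:L}
R^{1/2}\leq L\leq\eta^{-2},\qquad L\eta\leq R^{1/2},\qquad rL/R\leq\delta .
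\end{equation}
Let $\T$ be a set of tubes at scale $R$, with at most $m$ tubes for each label. In the band case we assume that the labels lie within $O(r)$ of a band.

\subsection{Plates}
For each plane in an $\eta$-net of planes through the origin, tile $\R^3$ by parallel boxes of dimensions $R^{1/2}\times L\times L$. We call these \emph{plates}. The plane of a plate $P$ is $\Pi_P$, and the time coordinate of its centre is $t_P$.

A tube is \emph{incident} to $P$ if its core meets the dilate $H^{C_0}P$ with direction within $H^{C_0}\eta$ of $\Pi_P$. Here $C_0$ is a large absolute constant. If $P$ has an incident tube, then $\Pi_P$ is transverse to the horizontal plane $\{t=0\}$. We let $e_P$ be a horizontal unit vector in $\Pi_P$.

Let $T$ be incident to $P$ and $P'$. Vary the core of $T$ by fixing its position at time $t_P$ and moving its slope there in the direction $e_P$. Let $J_{T,P}(t)\in\R^2$ be the resulting variation field. The \emph{twist} $\tw(T;P,P')$ is the sine of the angle between the lines spanned by $J_{T,P}(t_{P'})$ and $e_{P'}$. Put
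\[
\gamma:=r\quad\text{in the general case},\qquad\gamma:=\kappa^5r^3\quad\text{in the band case}.
\]

\begin{definition}
A triple $(T;P,P')$ as above, with $|t_P-t_{P'}|\geq\kappa R$, is \emph{good} if
\[
\max\{\tw(T;P,P'),\,\kappa^{-C_2}\eta\}\geq\gamma ,
\]
and \emph{bad} otherwise. Here $C_2$ is a large absolute constant.
\end{definition}

\subsection{Twisting}
The next lemma is the only place in the proof of Theorem~\ref{thm:main} I) where the contact order is used.

\begin{lemma}\label{lem:twist}
Suppose that $(T;P_i,P_j')$ is bad for $i=1,2$ and $1\leq j\leq5$, where the times $t_{P'_j}$ are $\kappa R$-separated.
\begin{enumerate}[i)]
\item In the general case, $\Pi_{P_1}$ and $\Pi_{P_2}$ make an angle $O(r)$, and both lie within $O(r)$ of the vector $(v(y_T),1)$.
\item In the band case, $|t_{P_1}-t_{P_2}|\lesssim\kappa R$.
\end{enumerate}
\end{lemma}

\begin{proof}
Divide all lengths by $R$, and put $s_i:=t_{P_i}$.

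By (M1), $J_{T,P_i}(t)=(t-s_i)(e_{P_i}+O(r))$. So in the general case both $e_{P_i}$ are within $O(r)$ of $\pm e_{P_1'}$. Badness also gives $H^{C_0}\eta\leq r$, and i) follows.

For ii), we differentiate the equation $\partial_y\varphi=\omega$ and use (M3). Put $u:=t_0+rt$, $u_i:=t_0+rs_i$ and $\tilde M(u):=M(u)-M(u_2)$. Then, up to a common matrix factor which is bounded and has bounded inverse,
\[
J_{T,P_i}(t)=r^{-1}\big(\tilde M(u_i)-\tilde M(u)\big)e_i,\qquad|e_i|\sim1 .
\]
Hence $r^2|\det(J_{T,P_1},J_{T,P_2})|$ is comparable to $|G(u)|$, where
\[
G(u):=\det(e_1,e_2)\det\tilde M(u)-\det\big(\tilde M(u_1)e_1,\tilde M(u)e_2\big).
\]
The function $G$ is a linear combination of the functions \eqref{eq:five}. By H2$^+$), its coefficient vector has norm $\gtrsim|\tilde M(u_1)e_1|\gtrsim r|s_1-s_2|$.

Badness gives $|G|\lesssim r^2\gamma$ at five points which are $\kappa r$-separated. By divided differences, for each $0\leq j\leq4$ there is a point within $O(r)$ of $t_0$ at which $|G^{(j)}|\lesssim r^2\gamma(\kappa r)^{-4}$. The Wronskian of \eqref{eq:five} is bounded below, so the coefficient vector obeys the same bound. Thus $|s_1-s_2|\lesssim\gamma r^{-3}\kappa^{-4}=\kappa$.
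\end{proof}

\subsection{Counting tubes}

\begin{lemma}\label{lem:count}
Let $P$ be a plate which is incident to two tubes of $\T$ with labels at least $H^{-1}$ apart. Consider the triples $(T,P',T')$ such that $T,T'\in\T$, the triple $(T;P,P')$ is good, $T'$ is incident to $P'$, and $|y_T-y_{T'}|\geq H^{-1}$. Their number is
\[
\lessapprox m^2R^{3/2}\eta\,w^{-2}.
\]
\end{lemma}

\begin{proof}
Divide all lengths by $R$. Plates then have dimensions $\delta\times\ell\times\ell$, where $\ell:=\delta/w\leq\delta^{1/2}$ and $(\eta+r)\ell\lesssim\delta$. We identify each tube with its core $t\mapsto T(t)\in\R^2$.

\step{Step 1: Reduction to pairs.}
For $|t-t_{P'}|\lesssim H^C\ell$, both $T$ and $T'$ stay within $O(H^C\delta)$ of the central plane of $P'$. Their slopes differ by $\gtrsim H^{-1}$ at all times. So there is a time $t^*$ in this range with $|T(t^*)-T'(t^*)|\lesssim H^C\delta$.

The pair $(T,T')$ determines this crossing point up to $O(H^C\delta)$ and determines $\Pi_{P'}$ up to $O(H^C\eta)$. It therefore determines $P'$ up to $O(H^C)$ choices, and it suffices to count pairs. By dyadic decomposition we may assume that
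\[
\max\{\tw(T;P,P'),\kappa^{-C_2}\eta\}\sim\gamma'\qquad\text{for some }\gamma'\gtrsim\gamma .
\]

\step{Step 2: Localising the crossing time.}
Fix $T'$. We claim that $t^*$ lies in $O(1)$ intervals of total length $O^*(\eta/\gamma')$. This is trivial if $\gamma'\lesssim\kappa^{-C_2}\eta$, so assume that the twist is about $\gamma'$ and is at least $\kappa^{-C_2}\eta$.

Consider the curves through the centre of $P$ with direction in $\Pi_P$. For $|t-t_P|\geq\kappa/2$ they sweep out a surface $\{F=0\}$. By (M1), $F$ is an affine function vanishing on the central plane of $P$, with gradient of size about $1$, plus an error which is $O^*(r)$ in $C^2$. It is semialgebraic of bounded complexity.

At time $t_P$, the position of $T$ differs from the centre of $P$ by $ae_P+O^*(\delta)$, where $a=O^*(\ell)$. Its slope differs from that of one of the curves above by $O^*(\eta)$. Since $r\ell\lesssim\delta\leq\eta$, property (M1) shows that $T$ is this curve translated by $ae_P$, up to an error which is $O^*(\eta)$ in $C^1$. The same comparison holds for the variation fields. It follows that, at the point $(T(t^*),t^*)$, each of the quantities
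\[
F,\qquad\frac{\ud}{\ud t}F(T(t),t),\qquad\langle\partial_xF,J_{T,P}(t_{P'})\rangle
\]
is $O^*(\eta)$, with an exponent independent of $C_2$. For the last one, note that the direction of $J_{T,P}$ changes by $O^*(r\ell)$ between $t_{P'}$ and $t^*$.

The slopes of $T'$ and $T$ at $t^*$ differ by $ce_{P'}+O^*(\eta)$, where $|c|\gtrsim H^{-1}$. So, if $C_2$ is large, the function $q(t):=F(T'(t),t)$ satisfies
\[
|q(t^*)|\lessapprox\eta,\qquad|q'(t^*)|\gtrsim\gamma'/H .
\]
The function $q$ does not depend on $T$. The set defined by these two inequalities is a union of $O(1)$ intervals, and $q$ is monotone on each of them. The claim follows.

\step{Step 3: Counting $T$.}
Fix $T'$ and confine $t^*$ to an interval of length $\ell$. We claim that there are $O^*(m/w)$ possible tubes $T$.

The label of $T$ is determined by a point $\bx$ in the dilate of $P$ and a point $\bz$ within $O^*(\delta)$ of the given piece of $T'$. By (M1), $v(y_T)$ is the slope of the chord from $\bx$ to $\bz$, up to an error which is $O^*(r)$ in $C^1$. So $v(y_T)$ lies in a disc of radius $O^*(\ell)$. This proves the claim when $w=1$.

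In the band case, let $\nu$ and $c$ define the band, and put $\Lambda(x,t):=\langle\nu,x\rangle-ct$. Then
\[
\langle\nu,v(y_T)\rangle-c=\frac{\Lambda(\bz)-\Lambda(\bx)}{t_\bz-t_\bx}+O^*(r)\qquad\text{in }C^1,
\]
and the quotient itself is $O^*(r)$. The form $\Lambda$ is $O(r)$ on the unit tangents of $T'$. It is $O^*(r)$ on unit vectors in $\Pi_P$, by the hypothesis on $P$. Hence $\langle\nu,v(y_T)\rangle$ varies by $O^*(r\ell+\delta)=O^*(\delta)$. So $v(y_T)$ lies in a rectangle of dimensions $O^*(\ell)\times O^*(\delta)$, which accounts for $O^*(1/w)$ labels.

\step{Step 4: Counting $T'$.}
In the band case there are $O(mwR)$ tubes $T'$ in all. Since $\eta/\gamma\geq\ell$, Steps 2 and 3 bound the number of pairs by
\[
\lessapprox mwR\cdot\frac{\eta}{\gamma\ell}\cdot\frac mw\lessapprox m^2R^{3/2}\eta w^{-2}.
\]

In the general case $\gamma'\gtrsim r$. As in Lemma~\ref{lem:twist} i), the planes $\Pi_P$ and $\Pi_{P'}$ make an angle $O^*(\gamma')$. So $(v(y_{T'}),1)$ lies within $O^*(\gamma')$ of $\Pi_P$, which leaves $O^*(m\gamma'R)$ tubes $T'$. The number of pairs is therefore
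\[
\lessapprox m\gamma'R\cdot\frac{\eta}{\gamma'\delta}\cdot m=m^2R^{3/2}\eta .\qedhere
\]
\end{proof}

\section{Polynomial partitioning}\label{sec:poly}

\subsection{Finding algebraic structure}
Let $X$ be a subset of positive measure of a dyadic cube of side $R$. Let $d$ be a large constant depending on $N$ and $\beta$. We construct a tree, each node of which is a subset $X_0\subset X$ of a dyadic cube of some side $\rho$. The root is $X$, and nodes with $\rho\leq H^{10}$ have no children.

Suppose that $\rho>H^{10}$. By \cite[Corollary 1.7]{Guth}, there is a product of non-singular polynomials, of total degree at most $d$, whose zero set $Z$ divides $\R^3$ into $O(d^3)$ open sets. Each of these contains $O(d^{-3})$ of the measure of $X_0$.

Put $\sigma:=H^2\rho^{1/2}$. A dyadic cube of side $\rho^{1/2}$ is a \emph{wall cube} if its centre lies within $\sigma$ of $Z$. The children of $X_0$ are of two types.
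\begin{itemize}
\item \emph{Cellular children.} For each dyadic subcube of side $\rho/d$ and each of the open sets, take the part of $X_0$ which lies in both and in no wall cube.
\item \emph{Wall children.} For each dyadic subcube of side $\rho/H$, take the part of $X_0$ which lies in it and in a wall cube.
\end{itemize}

For each wall cube fix a point $z\in Z$ within $\sigma$ of its centre. Let $\Pi_z$ be the tangent plane at $z$ of one of the non-singular factors. We call $z$ a \emph{wall point at scale $\rho$} for all points of $X_0$ in that cube. Each point of $X$ has $O(1/\beta)$ wall points.

Let $\cD(z)$ be the set of slopes $u$, in a fixed large disc, such that $(u,1)\in\Pi_z$ and the curve through $z$ with slope $u$ stays within $C_3\sigma$ of $Z$ for time $\rho/H$ on either side of $z$. Here $C_3$ is a large constant. By (M2), $\cD(z)$ is a union of $O_d(1)$ intervals on a line. We say that $z$ is \emph{flat} if one of them has length at least $H^{-1}$.

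Let $V(z;y)$ be the slope at $z$ of the curve with label $y$ through $z$.
\begin{itemize}
\item If $z$ is flat, let $l_z(y)$ be the signed distance from $(V(z;y),1)$ to $\Pi_z$.
\item If $z$ is not flat, call a sector \emph{exceptional} for $z$ if it lies within $H^{-1}$ of $\{y:V(z;y)\in\cD(z)\}$. There are $O_d(1)$ such sectors.
\end{itemize}

\begin{lemma}\label{lem:flat}
Fix a node of side $\rho$, and consider its flat points in a ball of radius $\min\{\rho,R^{1/2}/r\}$. Their planes $\Pi_z$ lie within $H^C\rho^{-1/2}$ of $O(H^C)$ planes.
\end{lemma}

\begin{proof}
Divide all lengths by $\rho$. Put $\sigma':=\sigma/\rho\geq\delta$ and $r':=r\rho/R$. By (M1), the curves are straight up to $O(r')$, and any two of the points satisfy $r'|z-z'|\lesssim\delta$.

For each point choose an interval of length $H^{-1}$ in $\cD(z)$. Divide the points into $O(H^C)$ groups, within each of which the points, planes and intervals agree up to $H^{-10}$. Fix a group. The curves from $z$ with slopes in the chosen interval sweep out a surface within $C_3\sigma'$ of $Z$. In suitable affine coordinates, all these surfaces contain graphs of functions $F_z$ over one rectangle of area $\gtrsim H^{-3}$.

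The function $F_z$ is the affine function with graph $z+\Pi_z$ plus $r'$ times a smooth function of the variables and of $(z,\Pi_z)$. The derivatives of the latter are $O(H^C)$. Suppose that $\Pi_z$ and $\Pi_{z'}$ make an angle $\vartheta\geq H^{C'}\sigma'$, where $C'$ is large. Then some fixed directional derivative of $F_z-F_{z'}$ is $\gtrsim\vartheta$ on the whole rectangle. So the $\sigma'$-neighbourhoods of the two graphs overlap in volume $O(H^{-C'}\sigma')$.

Each of these neighbourhoods has volume $\gtrsim H^{-3}\sigma'$. By Wongkew's theorem \cite{Wongkew}, their union has volume $O_d(\sigma')$. Hence the group cannot contain $H^4$ points whose planes make pairwise angles of at least $H^{C'}\sigma'$.
\end{proof}

\subsection{The mass estimate}
Fix $\delta\leq\eta\leq H^{-5}$. The \emph{cells} $O$ are the first nodes on each branch whose side is at most $\eta^{-2}$. All points of $X$ in a cube $Q$ of side $(H\eta)^{-1}$ belong to the same cell. They also have the same wall points at scales greater than $(H\eta)^{-2}$.

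An atom $(Q,\tau)$, with $Q$ meeting $X$, is \emph{admissible} if the following hold for each wall point $z$ of $Q$ at a scale greater than $\eta^{-2}$.
\begin{itemize}
\item If $z$ is flat, then $|l_z|>H^4\eta$ at some point of $\tau$.
\item If $z$ is not flat, then $\tau$ meets a sector which is not exceptional for $z$.
\end{itemize}
Define
\[
\mass_O(g):=\eta^{-2}\sum_{\text{strands}}\max\fm_g(Q,\tau)^2,
\]
where the maximum is over the admissible atoms of the strand for which $Q$ meets $O$.

\begin{proposition}\label{prop:mass}
For every $g\in L^2$ of bounded support,
\[
\sum_O|O|^{1/3}\mass_O(g)\lesssim H|X|^{1/3}\|g\|_2^2 .
\]
\end{proposition}

\begin{proof}
For a node $X_0$ at or above the level of the cells, let $\mathcal{K}(X_0)$ be the best constant in
\[
\sum_{O\subset X_0}|O|^{1/3}\mass_O(g)\leq\mathcal{K}(X_0)|X_0|^{1/3}\|g\|_2^2 .
\]
If $X_0$ is a cell, then $\mathcal{K}(X_0)\lesssim1$ by Lemma~\ref{lem:atoms} a).

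Otherwise $X_0$ has side $\rho>\eta^{-2}$, and we decompose $g$ into wave packets at scale $\rho$. Say that a packet is \emph{needed} by a child if the child has an admissible atom $(Q,\tau)$ such that $y_T\in3\tau$ and the core passes within $2H\rho^{1/2}$ of $Q$. When computing the masses below a child, we may replace $g$ by the sum of the packets that it needs.

\step{Cellular children.}
If a cellular child needs a packet, then the core enters the corresponding open set. By (M2), a packet is needed by $O_N(d)$ cellular children. Each of them has measure $O(d^{-3}|X_0|)$, so the powers of $d$ cancel.

\step{Wall children.}
Suppose that a wall child needs a packet with core $\Gamma$, because of an atom with wall point $z$. Then $|\Gamma(t)-z|\leq2\sigma$ for some $t$, where $\Gamma(t)$ now denotes a point of $\R^3$. Put $\vartheta:=H\sigma/\rho\leq H^3\eta$. One of the following occurs:
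\begin{enumerate}[i)]
\item $\Gamma'(t)$ makes an angle greater than $\vartheta$ with $\Pi_z$;
\item $\Gamma$ leaves the $2\sigma$-neighbourhood of $Z$ within time $2\rho/H$ of $t$;
\item neither of these.
\end{enumerate}

In case iii), $V(z;y_T)$ is within $O(\vartheta)$ of $\cD(z)$. Since $\vartheta\leq H^{-2}$, this contradicts admissibility, whether or not $z$ is flat.

In case ii), $t$ is within $2\rho/H$ of one of the $O_d(1)$ times at which $\Gamma$ enters or leaves the neighbourhood.

The times at which some point $z$ of a given factor of $Z$ satisfies i) form $O_d(1)$ intervals. On these intervals choose $z(t)$ semialgebraically. The function $z(t)-\Gamma(t)$ is $O(\sigma)$ and has bounded complexity, so its total variation is $O_d(\sigma)$. Its derivative has size $\gtrsim\vartheta$, because $z'(t)\in\Pi_{z(t)}$. So the intervals have total length $O_d(\sigma/\vartheta)=O_d(\rho/H)$.

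It follows that a packet is needed by $O_d(1)$ wall children.

\step{Conclusion.}
We have shown that
\[
\mathcal{K}(X_0)\leq C_N\max_{\text{cellular}}\mathcal{K}+C_{N,d}\max_{\text{wall}}\mathcal{K} .
\]
A branch has at most $\log R/\log d$ cellular steps and $1/\beta$ wall steps. Hence $\mathcal{K}(X)\lesssim(2C_N)^{\log R/\log d}$, which is at most $H$ when $d$ is large.
\end{proof}

\section{Concluding the argument}

\begin{proof}[Proof (of Proposition~\ref{prop:step})]
Normalise $\|f\|_*=1$ and decompose $f$ into wave packets at scale $R$. At the cost of a power of $\log R$, we may replace $f$ by a sum $\sum_{T\in\T}f_T$ with $\|f_T\|_2\sim\alpha$. Let $m$ be the largest number of tubes with a common label, and put $\fF:=\alpha^2\#\T$. Then $\fF$ is bounded by a constant times the original $\|f\|_2^2$, and
\begin{equation}\label{eq:norm}
\alpha^2\lesssim(mR)^{-1},\qquad\fF\lesssim w .
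\end{equation}
Every partial sum of the packets has $\|\cdot\|_*\lesssim1$.

Let $X$ be the set where $|Ef|\geq h$ in one dyadic cube of side $R$. We may assume that $h\geq R^{-10}\fF^{1/2}$. It suffices to show that one of the following holds:
\begin{equation}\label{eq:goal}
h^p|X|\lessapprox\fF,\qquad h^p|X|\lesssim H^{-1/3}\fB\fF,\qquad h^p|X|\lessapprox\cC^\flat\fF .
\end{equation}
The last option is allowed only in the general case. We assume that the last two options fail, and prove the first. Divide the time axis into intervals $I$ of length $\kappa R$.

\step{Step 1: Broadness.}
Call a sector \emph{significant} at $\bx$ if $|E(\psi_sf)(\bx)|\geq H^{-3}h$. If fewer than $H^{1/100}$ sectors are significant at $\bx\in X$, then $\max_s|E(\psi_sf)(\bx)|\gtrsim H^{-1/100}h$. By Lemma~\ref{lem:IH} i), such points make up less than half of $X$, since otherwise the second option holds. We discard them.

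Say that $X'\subset X$ \emph{carries} a family of functions $(F_s)$ if, at each point of $X'$, at least $H^{1/100}(\log R)^{-C}$ sectors satisfy $|F_s|\geq H^{-C}h$. In particular, two of these sectors are separated. Suppose that we split every $F_s$ into $(\log R)^{O(1)}$ terms. Then a $(\log R)^{-O(1)}$ proportion of $X'$ carries one of the resulting families. We will do this a bounded number of times, and keep the names $X'$ and $F_s$.

\step{Step 2: The bush estimate.}
We use Bourgain's bush argument \cite{Bourgain0}. Put $\mu:=(\#\T)^{1/2}$. As long as some point lies within $HR^{1/2}$ of at least $\mu$ remaining cores, remove those tubes. Relate them to the intervals within $\kappa R$ of the time of that point. This produces at most $\mu$ bushes.

A point with time in $I$ is close to $O^*(1)$ tubes of each bush unrelated to $I$. So it is close to $O^*(\mu)$ unrelated tubes in all. Each tube is related to $O(1)$ intervals. By Lemma~\ref{lem:IH} ii), the related packets cannot contribute $h/2$ on half of $X$. Theorem~\ref{thm:dec}, applied to the unrelated packets, and \eqref{eq:norm} now give
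\begin{equation}\label{eq:bush}
h^4|X|\lessapprox\mu\alpha^2\fF\lesssim\delta\fF .
\end{equation}

\step{Step 3: Selecting an angle.}
Construct the tree of \S\ref{sec:poly} for $X$. Consider the angles $\eta=\delta H^i\leq H^{-5}$ with $i\geq0$. Let $\chi$ be a smooth function equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. For $\bx\in X$ define
\[
\chi_\eta(y):=1-\prod_z\Big(1-\chi\big(l_z(y)/H^4\eta\big)\Big),
\]
where $z$ ranges over the flat wall points of $\bx$ at scales greater than $\eta^{-2}$. Note that $\chi_\delta=0$.

Put $\varrho_\eta:=\chi_{H\eta}-\chi_\eta$, except at the largest angle, where $\varrho_\eta:=1-\chi_\eta$. These functions sum to $1$. The function $\varrho_\eta$ is smooth at scale $\eta$. It depends only on the cube $Q$ of side $(H\eta)^{-1}$ which contains $\bx$. It vanishes wherever $|l_z|\leq H^4\eta$ for some $z$ in the product above.

Except at the largest angle, $\varrho_\eta$ is supported where $|l_z|\leq2H^5\eta$ for some flat wall point $z$ at a scale greater than $(H\eta)^{-2}$. We split it smoothly into $O(1)$ pieces, one for each such $z$. At the largest angle, every direction is within $H^C\eta$ of any given plane.

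At each point discard the $O(1)$ exceptional sectors, and then pigeonhole. We obtain an angle $\eta$, a plane $\Pi(Q)$ and a multiplier $\varrho^Q$ for each cube, and a set $X'$ with $|X'|\geq H^{-1}|X|$ which carries $(F_s[f])$. Here
\[
F_s[g](\bx):=\sum_\tau E(\psi_\tau\psi_s\varrho^Qg)(\bx)\qquad(\bx\in Q),
\]
and $F_s[g]:=0$ on $Q$ if $s$ is exceptional for a wall point of $Q$ at a scale greater than $\eta^{-2}$. Every atom which occurs is admissible, and its direction lies within $H^C\eta$ of $\Pi(Q)$.

We may also assume that the cells meeting $X'$ have measure about $|X|/D^3$, for some $D$. Proposition~\ref{prop:mass} then gives
\begin{equation}\label{eq:mass}
\sum_{O\cap X'\neq\emptyset}\mass_O(g)\lesssim HD\|g\|_2^2\qquad\text{for all }g .
\end{equation}

Two strands from separated sectors share $O(H^C)$ cubes $Q$. A strand contains $O(H^C/\eta)$ cubes of a cell. So Lemma~\ref{lem:atoms} d) gives
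\[
h^4|X'\cap O|\lesssim H^C\eta\,\mass_O(f)^2,\qquad h^2|X'\cap O|\lesssim H^C\eta^{-2}\mass_O(f).
\]
At least $H^{-C}D^3$ cells satisfy $|X'\cap O|\gtrsim H^{-C}|X|/D^3$. By \eqref{eq:mass}, one of them has $\mass_O(f)\lesssim H^CD^{-2}\fF$. Using this cell and \eqref{eq:norm}, we obtain
\begin{equation}\label{eq:I}
h^4|X|\lessapprox\eta wD^{-1}\fF,\qquad h^2|X|\lessapprox\eta^{-2}D\fF .
\end{equation}

Square the product of these two bounds and multiply by \eqref{eq:bush}. This gives
\[
h^{16}|X|^5\lessapprox(w/\eta)^2\delta\,\fF^5 ,
\]
which proves \eqref{eq:goal} if $\eta\geq w\delta^{1/2}$. From now on we assume that $\eta<w\delta^{1/2}$. Then \S\ref{sec:geom} applies, and each $\Pi(Q)$ is the plane of a flat wall point.

We record one more consequence of Lemma~\ref{lem:atoms} d). If $X'$ carries $(F_s[g])$ on a cube $Q$, then interpolation between the $L^2$ and $L^4$ bounds gives
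\begin{equation}\label{eq:sq}
h^p|X'\cap Q|\lesssim H^C|Q|\Big(\sum_\tau\fm_g(Q,\tau)^2\Big)^{p/2}.
\end{equation}

\step{Step 4: Removing the tubes that do not twist.}
Assign to each $Q$ the plate $P(Q)$ which contains $\bx_Q$ and whose plane is nearest to $\Pi(Q)$. Only packets incident to $P(Q)$ contribute to $F_s$ on $Q$.

Let $n(P,s)$ be the number of tubes of $\T$ which are incident to $P$ and whose labels lie within $H^{-1}$ of the sector $s$. By pigeonholing, we may set $F_s:=0$ on $Q$ unless $n\leq n(P(Q),s)<2n$, for a fixed $n\geq1$. Let $\cP$ be the set of plates assigned to cubes meeting $X'$. Every $P\in\cP$ has many sectors with at least $n$ incident tubes.

For $T\in\T$ and an interval $I$, consider the plates $P\in\cP$ which are incident to $T$ and have $t_P\in I$. Call the $100$ intervals with the most such plates \emph{heavy} for $T$. Let $b(T)$ be the number of plates in the lightest of them. Choose $20$ heavy intervals which are pairwise non-adjacent.

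Let $P\in\cP$ be incident to $T$, with $t_P$ at least $\kappa R$ away from every heavy interval. Call $P$ \emph{rigid} for $T$ if, in at least $13$ of the $20$ intervals, $(T;P,P')$ is bad for more than half of the plates $P'$. If $P$ is not rigid, then there are at least $b(T)/2$ good triples $(T;P,P')$ with $P'\in\cP$.

Two rigid plates have a common bad plate in at least $6$ of the $20$ intervals. So Lemma~\ref{lem:twist} applies to any two rigid plates of $T$.

Relate $T$ to the intervals within $\kappa R$ of a heavy one. In the band case, relate it also to the intervals which contain the centre of a rigid plate. By Lemma~\ref{lem:twist} ii), each tube is related to $O(1)$ intervals. Let $f_I$ be the sum of the packets related to $I$. On cubes with $t_{P(Q)}\in I$, split $f=f_I+(f-f_I)$.

Suppose that the terms $F_s[f_I]$ are carried by a constant proportion of $X'$. Then \eqref{eq:sq}, Lemma~\ref{lem:atoms} c) and Lemma~\ref{lem:IH} ii) give
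\[
h^p|X|\lesssim H^C\kappa^\eps\fB\sum_I\|f_I\|_2^2\lesssim H^{-1}\fB\fF ,
\]
provided that $C_1$ is large. This is the second option in \eqref{eq:goal}, which we have excluded.

So we may pass to the unrelated packets. We restrict to the cubes with $t_{P(Q)}$ in one interval $I$, which costs a factor of $\kappa$ in the measure of $X'$. We also restrict to the tubes with $b(T)\sim b$, for some $b\geq1$. Tubes with $b(T)=0$ make no contribution. In the band case, none of the remaining plates is rigid for any of the remaining tubes.

In the general case we need one more reduction. Divide the space of planes into classes of diameter about $r$. If $T$ has a rigid plate, give $T$ the class of the plane of one such plate. Put all other tubes in one extra class. By Lemma~\ref{lem:twist} i), a plate $P$ can be rigid only for tubes from a set $\mathcal N(P)$ of $O(1)$ classes near $\Pi_P$. The packets of each of these classes are supported in $O(1)$ bands. Also, rigid plates exist only if $r\geq\eta\geq\delta$.

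Suppose that the contribution of the classes in $\mathcal N(P(Q))$ is carried by a constant proportion of $X'$. Then \eqref{eq:sq} and Lemma~\ref{lem:atoms} c), summed over the classes, give $h^p|X|\lessapprox\cC^\flat\fF$. We have excluded this too. So the other classes contribute a carried family.

To make this last function independent of the plate, choose a uniformly random set $\mathcal U$ of classes. Keep the tubes whose class is in $\mathcal U$, and keep the plates with $\mathcal N(P)\cap\mathcal U=\emptyset$. A given plate is kept with probability $\gtrsim1$. Condition on this event. Replacing $\mathcal U$ by its complement outside $\mathcal N(P)$ preserves the distribution, and the two choices give functions which add up to the carried one. So each point of $X'$ survives with probability $\gtrsim1$, and we fix a good $\mathcal U$.

In both cases we now have a set $\T'\subset\T$ and a set $X'$ with $|X|\lessapprox|X'|$. The set $X'$ carries $(F_s[f'])$, where $f':=\sum_{T\in\T'}f_T$. Let $\cP'$ be the set of plates assigned to its cubes. Each $T\in\T'$ is incident to $O(b)$ plates of $\cP'$, and none of them is rigid for $T$.

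For $P\in\cP'$, count the tubes of $\T'$ which contribute to $n(P,s)$ for some sector $s$ with $n(P,s)<2n$. Let $n'$ be the largest such count, so that $n'\lesssim H^2n$. Each of these tubes $T$ has $\gtrsim b$ good triples $(T;P,P')$. Each such $P'$ is incident to at least $n$ tubes whose labels are at least $H^{-1}$ away from $y_T$. So Lemma~\ref{lem:count} gives
\begin{equation}\label{eq:n}
n'^2b\lessapprox n'bn\lessapprox m^2R^{3/2}\eta w^{-2}.
\end{equation}

\step{Step 5: Estimates in the plates.}
Slice each plate into \emph{thin plates} $\pi$ of dimensions $\eta^{-1}\times L\times L$. Cut each strand into \emph{segments} $\varsigma$ of duration $L$, whose volume is $|\varsigma|\sim L\eta^{-2}$. For each $\tau$, group the segments into \emph{thick segments} of width $R^{1/2}$.

Each atom $(Q,\tau)$ occurring in some $F_s$ determines a segment $\varsigma$ and a thin plate $\pi\subset P(Q)$, namely those containing $\bx_Q$. By \eqref{eq:L}, $\varsigma$ lies in $H^C\pi$.

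By pigeonholing, we may assume that all these atoms satisfy $\fm_{f'}(Q,\tau)\sim a$. We may also assume that there are about $\nu\geq1$ tubes $T\in\T'$ which have $y_T\in3\tau$ and pass within $H^2R^{1/2}$ of the thick segment of the atom. These tubes are among those counted by $n'$ for $P(Q)$. We discard the cubes which no longer meet $X'$.

Let $\mathcal S$ be the number of segments determined by the atoms. Let $\mathcal S_1$ be the number of pairs $(\varsigma,\pi)$ so determined, and put $\fM:=\mathcal S_1|\varsigma|a^2$.

The $L^2$ bound in Lemma~\ref{lem:atoms} d) gives
\begin{equation}\label{eq:two}
h^2|X|\lessapprox\mathcal S|\varsigma|a^2 .
\end{equation}
A plate involves $O^*(n'/\nu)$ thick segments. Each of them contributes $O^*(\eta R^{1/2})$ segments to any one thin plate. Two segments from separated sectors share $O^*(1)$ cubes. So the bilinear bound in Lemma~\ref{lem:atoms} d) gives
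\begin{equation}\label{eq:four}
h^4|X|\lessapprox\eta^{-3}a^4\cdot\eta R^{1/2}\frac{n'}{\nu}\cdot\mathcal S_1\sim\frac{wn'}{\nu}\mathcal S_1|\varsigma|a^4 .
\end{equation}

Next, apply Lemma~\ref{lem:atoms} b) at every point of each segment. The terms with $|k|>H$ are negligible. The other modulations move the tubes by $O(H/\eta)=O(HR^{1/2})$. Theorem~\ref{thm:dec}, applied for each $\tau$ and $k$ and summed, gives
\begin{equation}\label{eq:dec}
\mathcal S|\varsigma|a^4\lessapprox\nu\alpha^2\fF .
\end{equation}
Multiplying \eqref{eq:two} and \eqref{eq:four}, and using \eqref{eq:dec} and \eqref{eq:norm}, we obtain
\begin{equation}\label{eq:six}
h^6|X|^2\lessapprox\frac{wn'}{mR}\,\fM\,\fF .
\end{equation}

We bound $\fM$ in two ways. First, a segment is paired with $O^*(1)$ thin plates inside a given plate $P$. Only packets incident to $P$ contribute to the atoms of $P$. So Lemma~\ref{lem:atoms} a), applied in each plate, gives
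\[
\fM\lessapprox L\alpha^2\,\#\{(T,P)\in\T'\times\cP':T\text{ is incident to }P\}\lesssim Lb\fF .
\]

Second, fix a cell $O$ and a strand. The strand has $O(\eta^{-2}/L)$ segments which meet $O$. The planes $\Pi(Q)$ for the cubes of $O$ come from $O(H^C)$ nodes: the $O(1)$ ancestors at which the branch entered a wall, and the nodes at or below $O$ of side greater than $(H\eta)^{-2}$. We have $L\leq\min\{\eta^{-2},R^{1/2}/r\}$. So, by Lemma~\ref{lem:flat}, along any one segment these planes take $O(H^C)$ values, up to an error of $\eta$.

Hence the atoms of $O$ in the given strand produce $O^*(\eta^{-2}/L)$ pairs $(\varsigma,\pi)$. If they produce any, then the strand contributes $\gtrsim\eta^{-2}a^2$ to $\mass_O(f')$. By \eqref{eq:mass},
\[
\fM\lessapprox\eta^{-2}\sum_O\mass_O(f')\lessapprox\eta^{-2}D\fF .
\]

\step{Step 6: Conclusion.}
Insert the geometric mean of the two bounds for $\fM$ into \eqref{eq:six}. Then use \eqref{eq:n} and $L=R^{1/2}/w$ to obtain
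\[
h^6|X|^2\lessapprox R^{-1}\big(R^{3/2}\eta\cdot L\eta^{-2}D\big)^{1/2}\fF^2=\Big(\frac{D}{\eta w}\Big)^{1/2}\fF^2 .
\]
Square this and multiply by the first bound in \eqref{eq:I}. The parameters $D$, $\eta$ and $w$ cancel, leaving
\[
h^{16}|X|^5\lessapprox\fF^5 .
\]
This is the first option in \eqref{eq:goal}. Proposition~\ref{prop:step} follows, and with it Theorem~\ref{thm:main}.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BHR} F. Ballesta-Yag\"ue, J. Hickman and H. Roy, \emph{Oscillatory integral operators of arbitrary signature: beyond the universal estimates}, arXiv:2611.26265.
\bibitem{BPR} S. Basu, R. Pollack and M.-F. Roy, \emph{Algorithms in real algebraic geometry}, 2nd ed., Springer, 2006.
\bibitem{Bourgain0} J. Bourgain, \emph{Besicovitch type maximal operators and applications to Fourier analysis}, Geom. Funct. Anal. \textbf{1} (1991), 147--187.
\bibitem{Bourgain} J. Bourgain, \emph{$L^p$-estimates for oscillatory integrals in several variables}, Geom. Funct. Anal. \textbf{1} (1991), 321--374.
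\bibitem{BG} J. Bourgain and L. Guth, \emph{Bounds on oscillatory integral operators based on multilinear estimates}, Geom. Funct. Anal. \textbf{21} (2011), 1239--1295.
\bibitem{CGGHIW} M. Chen, S. Gan, S. Guo, J. Hickman, M. Iliopoulou and J. Wright, \emph{Oscillatory integral operators and variable Schr\"odinger propagators: beyond the universal estimates}, arXiv preprint, 2024.
\bibitem{DGGZ} S. Dai, L. Gong, S. Guo and R. Zhang, \emph{Oscillatory integral operators on manifolds and related Kakeya and Nikodym problems}, Camb. J. Math. \textbf{12} (2024).
\bibitem{DGL} X. Du, L. Guth and X. Li, \emph{A sharp Schr\"odinger maximal estimate in $\R^2$}, Ann. of Math. \textbf{186} (2017), 607--640.
\bibitem{GLX} S. Guo, D. Liu and Y. Xi, \emph{Curved Kakeya sets for generic phases in odd dimensions}, arXiv:2508.17706.
\bibitem{GWZ} S. Guo, H. Wang and R. Zhang, \emph{A dichotomy for H\"ormander-type oscillatory integral operators}, Invent. Math. \textbf{238} (2024).
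\bibitem{Guth} L. Guth, \emph{A restriction estimate using polynomial partitioning}, J. Amer. Math. Soc. \textbf{29} (2016), 371--413.
\bibitem{GHI} L. Guth, J. Hickman and M. Iliopoulou, \emph{Sharp estimates for oscillatory integral operators via polynomial partitioning}, Acta Math. \textbf{223} (2019), 251--376.
\bibitem{GIOW} L. Guth, A. Iosevich, Y. Ou and H. Wang, \emph{On Falconer's distance set problem in the plane}, Invent. Math. \textbf{219} (2020), 779--830.
\bibitem{Hormander} L. H\"ormander, \emph{Oscillatory integrals and multipliers on $FL^p$}, Ark. Mat. \textbf{11} (1973), 1--11.
\bibitem{ILX} A. Iosevich, B. Liu and Y. Xi, \emph{Microlocal decoupling inequalities and the distance problem on Riemannian manifolds}, Amer. J. Math. \textbf{144} (2022).
\bibitem{KR} N. H. Katz and K. M. Rogers, \emph{On the polynomial Wolff axioms}, Geom. Funct. Anal. \textbf{28} (2018), 1706--1716.
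\bibitem{Lee} S. Lee, \emph{Linear and bilinear estimates for oscillatory integral operators related to restriction to hypersurfaces}, J. Funct. Anal. \textbf{241} (2006), 56--98.
\bibitem{Nadjimzadah} A. Nadjimzadah, \emph{New curved Kakeya estimates}, arXiv:2503.15760.
\bibitem{OpenAI} OpenAI, \emph{Local smoothing for the Euclidean wave equation}, preprint, October 2026.
\bibitem{Sogge} C. D. Sogge, \emph{Concerning Nikodym-type sets in 3-dimensional curved spaces}, J. Amer. Math. Soc. \textbf{12} (1999), 1--31.
\bibitem{Stein} E. M. Stein, \emph{Oscillatory integrals in Fourier analysis}, Beijing lectures in harmonic analysis, Princeton Univ. Press, 1986, 307--355.
\bibitem{Wang} H. Wang, \emph{A restriction estimate in $\R^3$ using brooms}, Duke Math. J. \textbf{171} (2022), 1749--1822.
\bibitem{WW} H. Wang and S. Wu, \emph{Restriction estimates using decoupling theorems and two-ends Furstenberg inequalities}, arXiv:2411.08871.
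\bibitem{Wisewell} L. Wisewell, \emph{Kakeya sets of curves}, Geom. Funct. Anal. \textbf{15} (2005), 1319--1362.
\bibitem{Wolff} T. Wolff, \emph{An improved bound for Kakeya type maximal functions}, Rev. Mat. Iberoamericana \textbf{11} (1995), 651--674.
\bibitem{Wongkew} R. Wongkew, \emph{Volumes of tubular neighbourhoods of real algebraic varieties}, Pacific J. Math. \textbf{159} (1993), 177--184.
\bibitem{Zahl} J. Zahl, \emph{A discretized Severi-type theorem with applications to harmonic analysis}, Geom. Funct. Anal. \textbf{28} (2018), 1131--1181.
\end{thebibliography}

\end{document}
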